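\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\od{\mathbb O(d)}
\def\dimh{\dim_{\mathcal H}}
\def\les{\lessapprox}
\def\ges{\gtrapprox}

\begin{document}

\title{Rigid motions and Mattila's intersection conjecture in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mattila's intersection conjecture in every dimension $d\ge2$. If $A,B\subset\R^d$ are Borel sets with $\mathcal H^{s_1}(A)>0$, $\mathcal H^{s_2}(B)>0$ and $s_1+s_2>d$, then for almost every orthogonal map $g$ the set $A\cap(gB+z)$ has Hausdorff dimension at least $s_1+s_2-d$ for a set of $z$ of positive measure. We also show that $\dimh(A-gB)\ge\min\{d,\dimh A+\dimh B\}$ for almost every $g$. The proofs take place on the group of rigid motions, and use the three-dimensional Kakeya theorem of Wang and Zahl and a radial projection theorem of Ren.
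\end{abstract}

\maketitle

\section{Introduction}

A basic problem of geometric measure theory, going back to Mattila \cite{M84} and Kahane \cite{K86}, asks whether fractal sets in general position meet the way manifolds do. If $A,B\subset\R^d$ have dimensions $s_1,s_2$ with $s_1+s_2>d$, must a positive measure family of congruent copies of $B$ meet $A$ in a set of dimension $s_1+s_2-d$? The answer is yes if dilations are also allowed \cite{M84,K86}. For rigid motions, Mattila \cite{M85} proved it when one of the dimensions exceeds $\frac{d+1}2$, and he conjectured that this restriction is unnecessary for $d\ge2$; see \cite{M22,M23}.

Even the nonemptiness of the intersections is a problem: it amounts to $\mathcal L^d(A-gB)>0$ for almost every $g$ in the orthogonal group $\od$. Using the spherical average estimates of Wolff \cite{W99} and Du and Zhang \cite{DZ19}, Mattila \cite{M22} proved this when $s_1+\frac{d-1}ds_2>d$. In the plane, Pham, Shen and Tran \cite{PST26} recently obtained the sharp lower bound for the dimension of $A-gB$, together with results on its measure.

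We use the viewpoint of Greenleaf, Iosevich, Liu and Palsson \cite{GILP}. They study congruent configurations through the following measure, regarded as a function on the motion group, and they keep track of the stabilizers of the configurations.

\begin{definition}
Let $\mu_1,\mu_2$ be probability measures with compact support in $[0,1)^d$ such that $\mu_i(B(x,r))\lesssim r^{s_i}$. For $g\in\od$ and a Borel set $Q$, define $\nu_g^Q$ by
$$\int f\,d\nu_g^Q=\int\!\!\int_Q f(x-gy)\,d\mu_1(x)\,d\mu_2(y).$$
We write $\nu_g$ when $Q=\R^d$, and $dg$ for Haar probability measure.
\end{definition}

In \cite{GILP} the estimates for $\nu_g$ are in $L^2$ and above. Our first two results are estimates at the level of $L^1$, with sharp exponents. Throughout, $d\ge2$.

\begin{theorem}\label{spread}
Let $0\le m<1$ and $\gamma<\min\{s_1+s_2,\ d+m(s_1+s_2-d)\}$. Let $Q(x)$ be the cube containing $x$ in the grid of side $\delta^m$. There is $\eta>0$ such that
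$$(\mu_1\times\mu_2\times dg)\left\{(x,y,g):\nu_g^{Q(x)}\big(B(x-gy,\delta)\big)\ge\delta^\gamma\right\}\lesssim\delta^\eta,\qquad 0<\delta<1.$$
\end{theorem}

\begin{theorem}\label{decay}
Suppose $s_1+s_2>d$, and let $P_j$ be the Littlewood--Paley projection to frequencies $|\xi|\sim2^j$. There is $\eta>0$ such that, uniformly in $Q$ and $j\ge0$,
$$\int_{\od}\|P_j\nu_g^Q\|_{L^1(\R^d)}\,dg\lesssim2^{-\eta j}.$$
In particular, $\nu_g$ is absolutely continuous for almost every $g$.
\end{theorem}

Together they settle the conjecture.

\begin{theorem}\label{main}
Let $A,B\subset\R^d$ be nonempty Borel sets. For almost every $g\in\od$,
\begin{equation}\label{dimsum}
\dimh(A-gB)\ge\min\{d,\ \dimh A+\dimh B\}.
\end{equation}
If $\mathcal H^{s_1}(A)>0$, $\mathcal H^{s_2}(B)>0$ and $s_1+s_2>d$, then for almost every $g\in\od$,
\begin{equation}\label{inter}
\mathcal L^d\left\{z:\dimh\big(A\cap(gB+z)\big)\ge s_1+s_2-d\right\}>0.
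\end{equation}
\end{theorem}

\begin{remark}
For sets of equal dimension, the threshold for $\mathcal L^d(A-gB)>0$ in \cite{M22} is $\frac{d^2}{2d-1}$, which is $\frac95$ in $\R^3$. Theorem \ref{main} lowers it to the optimal value $\frac d2$; see Section \ref{secsharp}. The same threshold occurs in Falconer's distance problem, recently resolved in \cite{OAI} (see also \cite{ILLLR}). We do not use that result.
\end{remark}

\begin{remark}
For Theorem \ref{spread} we restrict $g$ to a random coset of $SO(2)$. Pairs $(x,y)$ then become lines in $\R^3$, as in the work of Elekes and Sharir \cite{ES} and Guth and Katz \cite{GK}. These lines are not known in advance to satisfy the hypotheses of the Kakeya theorem \cite{WZ}. We show that a failure produces reflections, and that these generate an entire stabilizer, which is impossible for a product measure.

For Theorem \ref{decay}, averaging over stabilizers of points shows that high frequencies survive only if the intersections $A\cap(gB+z)$ are collinear at coarse scales. This step is related to planiness \cite{KLT} and to the high--low method \cite{GSW}. Collinearity forces one of the sets into a very thin slab, and we reach a contradiction by thickening it.
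\end{remark}

\section{Entropy conventions and three lemmas}

Theorems \ref{spread} and \ref{decay} assert power savings. If one fails, we obtain scales $\delta\to0$ and events of probability $\delta^{o(1)}$. All objects below depend on the term of such a sequence. We write $X\les Y$ for $X\le\delta^{-o(1)}Y$, and $X\approx Y$ if also $Y\les X$. In Sections 2--4, $O(Y)$ denotes a quantity of size $\les Y$. The following bookkeeping is an elementary version of Hrushovski's coarse dimension \cite{H}.

A \emph{refinement} consists of passing to a subsequence and conditioning on events of probability $\approx1$. A \emph{variable} is a random vector $u$ of size $\les1$; rotations, lines and planes are regarded as such. For $0\le t\le1$, let $u_t$ be $u$ rounded down to the grid of side $\delta^t$. Let $U$ be a finite tuple of rounded variables. By dyadic pigeonholing, after a refinement there is a number $h(U)$ such that
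\begin{equation}\label{regular}
U\text{ takes }\les\delta^{-h(U)}\text{ values, each with probability }\les\delta^{h(U)}.
\end{equation}
This property survives every further refinement, \emph{with the same value of $h(U)$}. By a diagonal argument we can arrange it for countably many variables at all rational scales, and hence at all scales. We can also arrange that each variable has size $\delta^{r+o(1)}$ for some $r\in[0,\infty]$. We do this tacitly whenever a variable is introduced. Inside $h$, and when conditioning, $u$ means $u_1$.

By \eqref{regular}, $h$ is the limit of Shannon entropy divided by $\log(1/\delta)$. Thus $h(u|c)=h(u,c)-h(c)$ and $I(u;v|c)=h(u|c)-h(u|v,c)$ obey the usual rules, and they are Lipschitz in the scale parameters. We say that $u$ is \emph{determined} by $c$ if $h(u|c)=0$, and that $u,v$ are \emph{independent} given $c$ if $I(u;v|c)=0$. A variable in a $j$-dimensional manifold is \emph{generic over $c$} if $h(u|c)=j$. Upper bounds come from covering: if each value of $c$ confines $u$ to $\les\delta^{-j}$ cubes of side $\delta$, then $h(u|c)\le j$. In particular, a generic variable is at distance $\approx1$ from any hypersurface of bounded degree determined by $c$.

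We use three operations.
\begin{enumerate}
\item \emph{Fixing a typical value of $c$.} Outside a set of values of probability $o(1)$, conditioning on the value of $c$ preserves \eqref{regular} and replaces $h(\cdot)$ by $h(\cdot|c)$.
\item \emph{Sampling.} We may draw a new variable from a law that depends only on $c$. Given $c$, it is independent of all earlier variables. Independence survives refinement, because conditioning on an event of probability $\lambda$ creates at most $\log(1/\lambda)$ of mutual information.
\item \emph{Copying.} A \emph{copy of $u$ over $c$} is a variable $u'$ sampled from the conditional law of $u$ given $c$. The pair $(u',c)$ has the same entropies and satisfies the same geometric relations as $(u,c)$.
\end{enumerate}

The first lemma is a form of Marstrand's projection theorem.

\begin{lemma}\label{proj}
Let $\pi_\theta$ be linear maps, Lipschitz in a parameter $\theta$ from a ball or compact manifold, with $|\{\theta:|\pi_\theta w|\le\lambda|w|\}|\lesssim\lambda^j$ for all $w\ne0$ and $\lambda>0$. If $\theta$ is generic over $(u,c)$ and $m\le t$, then for some $r\in[m,t]$,
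$$h\big((\pi_\theta u)_t\,|\,u_m,\theta,c\big)\ge h(u_r|u_m,c)+j(t-r).$$
\end{lemma}

\begin{proof}
Let $u'$ be a copy of $u$ over $((\pi_\theta u)_t,u_m,\theta,c)$, and define $r$ by $\max\{|u-u'|,\delta^t\}\approx\delta^r$. Given $u_t,u_t'$, the parameter $\theta$ lies in a union of $\delta$-cubes of measure $\les\delta^{j(t-r)}$. Hence $I(u_t';\theta|u_t,c)\ge j(t-r)$, and
$$h(u_t|u_m,c)-h\big((\pi_\theta u)_t|u_m,\theta,c\big)=h(u_t'|u_t,\theta,c)\le h(u_t|u_r,c)-j(t-r).\qedhere$$
\end{proof}

\begin{theorem}[Wang--Zahl {\cite[Corollary 1.10]{WZ}}]\label{WZ}
For each $\epsilon>0$ there is $K$ such that the following holds for small $\delta$. Let $\mathbb T$ be a set of essentially distinct $\delta$-tubes in the unit ball of $\R^3$, such that each convex set $V$ contains at most $M|V|\delta^{-2}$ of them. If $|T\cap E|\ge\lambda|T|$ for all $T\in\mathbb T$, then $|E|\gtrsim\delta^\epsilon\lambda^KM^{-1}\delta^2\#\mathbb T$.
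\end{theorem}

\begin{lemma}\label{kakeya}
Let $q=(\xi,\eta)\in\C^2$ be bounded, let $\tau\in[-1,1]$ be generic over $(q,c)$, and put $\zeta=\xi+\tau\eta$. After a refinement there are $a\in[0,1]$ and a unit vector $e\in\C$ such that $h(\zeta|\zeta_a,\tau,c)=2(1-a)$, and such that $\big(e,(e\cdot\xi)_a,(e\cdot\eta)_a\big)$ is determined both by $(q,c)$ and by $(\zeta,\tau,c)$.
\end{lemma}

\begin{proof}
A \emph{plank} with widths $\delta\le w_1\le w_2$ is a set
$$\{q:\ |q-q^0|\le w_2,\ |e\cdot(\xi-\xi^0)|\le w_1,\ |e\cdot(\eta-\eta^0)|\le w_1\},\qquad |e|=1.$$
Associate to $q$ the $\delta$-tube around $\{(\tau,\xi+\tau\eta):|\tau|\le1\}$. The parameters of the tubes contained in a convex set $V$ lie in a plank with $w_1w_2\lesssim|V|$. Indeed, by convexity the differences of their endpoints, at either end, lie in a bounded dilate of a rectangle comparable to the middle cross-section of $V$.

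Fix a typical value of $c$. The $C\delta$-neighborhood $E$ of the values of $(\tau,\zeta)$ has $|E|\les\delta^{2-h(\zeta|\tau,c)}$. With probability $1-o(1)$, $q_1$ lies in a set $\mathcal Q$ of values whose tubes satisfy $|T\cap E|\ges|T|$. As long as some plank contains at least $\lambda w_1w_2\#\mathcal Q$ unassigned points of $\mathcal Q$, select it and assign these points to it. The selected planks have $\sum w_1w_2\le1/\lambda$. After a fixed linear change of variables, Theorem \ref{WZ} applies to a maximal $C\delta$-separated subset of the remainder $\mathcal Q'$, and gives $|E|\ges\#\mathcal Q'/(\lambda\#\mathcal Q)$. For a suitable $\lambda\approx1/|E|$ we get $\#\mathcal Q'\le\frac12\#\mathcal Q$. Repeating this $\lesssim\log(1/\delta)$ times covers $\mathcal Q$ by planks with $\sum w_1w_2\les|E|$.

Let $W$ be the plank assigned to $(q,c)$, with $w_1\approx\delta^a$ and $w_2\approx\delta^b$. Then $h(W|c)\le h(\zeta|\tau,c)-(2-a-b)$. Given $W$ and $\tau$, the point $\zeta$ lies in a rectangle of sides about $w_1,w_2$, so
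$$h(W,\zeta|\tau,c)\le h(W|c)+h(\zeta|W,\tau,c)\le h(W|c)+2-a-b\le h(\zeta|\tau,c).$$
Equality must hold throughout. Thus $W$ is determined by $(\zeta,\tau,c)$, and $h(\zeta|W,\tau,c)=2-a-b$. As $h(\zeta_a|W,\tau,c)\le a-b$, the lemma follows.
\end{proof}

The next theorem extends the planar work of Orponen, Shmerkin and Wang \cite{OSW}. We state only the case we need, and leave its exponents unspecified.

\begin{theorem}[Ren {\cite[Theorem 1.13]{Ren}}]\label{ren}
Let $1\le k<N$ and $k-1<\sigma<s\le k$. There are $C,\eta>0$ with the following property. Let $\lambda_1,\lambda_2$ be measures of mass at most $1$ in the unit ball of $\R^N$, with supports at distance $\gtrsim1$, and with $\lambda_i(B(x,r))\le r^s$. Suppose that $K\ge C$, $r_0\le1$, and the $r_0$-neighborhood of every $k$-plane has $(\lambda_1+\lambda_2)$-measure less than $1/K$. Then there is a set $E$ of pairs with $(\lambda_1\times\lambda_2)(E)\lesssim K^{-\eta}$ such that
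$$\lambda_2\{y\in T:(x,y)\notin E\}\lesssim(K/r_0)^Cr^\sigma$$
for every $x\in\operatorname{supp}\lambda_1$ and every $r$-tube $T$ through $x$.
\end{theorem}

\begin{lemma}\label{beck}
Let $1\le k<N$, $k-1<s\le k$ and $\sigma_0<s$. There is $\epsilon_0\in(0,1)$, depending only on these numbers, with the following property. Let $v\in\R^N$ lie within $O(\delta)$ of a line $L$, and let $\Lambda$ be a tuple containing $L$ and $c$. Suppose that
$$h(v_t|c)\ge st\quad(0\le t\le1),\qquad I(v;\Lambda|c)\le\sigma_0,$$
and that a copy $v'$ of $v$ over $\Lambda$ is independent of $v$ given $c$. Let $v^*$ consist of some of the coordinates of $v$, with $h(v_t^*|c)>(k-1)t$ for small $t>0$. Then, after a refinement, $v$ is an affine function of $v^*$ up to $O(\delta^{\epsilon_0})$, with coefficients of size $\les1$ determined by $c$.
\end{lemma}

\begin{proof}
Choose $\sigma$ with $\max\{\sigma_0,k-1\}<\sigma<s$, and $\epsilon_0$ with $\sigma-2C\epsilon_0>\sigma_0$. For each value of $c$, take the $k$-plane whose $\delta^{\epsilon_0}$-neighborhood is most likely to contain $v$. We claim that this conditional probability is $\approx1$.

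Otherwise it is less than $\delta^{2\epsilon}$ for some fixed $0<\epsilon<\epsilon_0$. Fix a typical value of $c$. By independence $|v-v'|\approx1$, so after a refinement and a dilation by a factor $\approx1$, the points $v,v'$ lie in two separated balls. Replace each by a uniformly random point of its $\delta$-cube. Their laws, multiplied by a factor $\approx1$, satisfy Theorem \ref{ren} with $K=\delta^{-\epsilon}$ and $r_0=\delta^{\epsilon_0}/2$. By independence and \eqref{regular}, $(v,v')\in E$ has probability $o(1)$. So $v'$ lies in a set, depending on $(v,L)$, of $\lambda_2$-measure $\les\delta^{\sigma-2C\epsilon_0}$. This gives $I(v';v,L)\ge\sigma-2C\epsilon_0$, whereas $I(v';v,L)\le I(v';\Lambda)\le\sigma_0$. The claim follows.

Refine so that $v$ lies in the chosen neighborhood. The projection $v\mapsto v^*$, restricted to the plane, has all singular values $\approx1$. For otherwise $v^*$ would lie within $\delta^t$ of a $(k-1)$-plane determined by $c$, for some $t>0$.
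\end{proof}

\section{Proof of Theorem \ref{spread}}

From now on $x,y\in\R^d$ are bounded variables, and
$$p=(x,y),\qquad z=x-gy,\qquad G=(g,z),\qquad D=\dim\od.$$
Thus $G$ is a rigid motion taking $y$ to $x$.

\begin{proposition}\label{formula}
Suppose that $x,y$ are independent and $g$ is generic over $p$. Then for $0\le m\le t\le1$,
\begin{equation}\label{eqformula}
h(z_t|p_m,g)=\min_{m\le r\le t}\big(h(p_r|p_m)+d(t-r)\big).
\end{equation}
\end{proposition}

This implies Theorem \ref{spread}. If the theorem fails, condition $\mu_1\times\mu_2\times dg$ on the set in its statement, which has measure $\approx1$. The hypotheses of the proposition hold, and $h(p_r)\ge(s_1+s_2)r$. For each value of $g_1$ there are $\lesssim\delta^{-\gamma}$ values of $(x_m,z_1)$, and these determine $y_m$. Hence
$$\gamma\ge h(p_m,z|g)\ge\min_{m\le r\le1}\big((s_1+s_2)r+d(1-r)\big),$$
a contradiction.

To prove the proposition we need a lemma on reflections. Let $\sigma_n$ denote reflection in the hyperplane $n^\perp$.

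\begin{lemma}\label{reflect}
Let $g\in\mathbb O(k)$, and let $n\in S^{k-1}$ be generic over $g$. If $h(\sigma_ng)\le h(g)$, then $g$ is generic.
\end{lemma}

\begin{proof}
Put $g^0=g$, $n^1=n$ and $g^1=\sigma_ng$. Since $h(g^1,n^1)=h(g)+k-1$, we have $h(g^1)=h(g)$, and $n^1$ is generic over $g^1$. Inductively let $(g^{i+1},n^{i+1})$ be a copy of $(g^{i-1},n^i)$ over $g^i$. Then $(n^1,\dots,n^k)$ is generic over $g$, $h(g^k)=h(g)$, and $g^k=\sigma_{n^k}\cdots\sigma_{n^1}g+O(\delta)$. The product of $k$ reflections defines a polynomial map of $(S^{k-1})^k$ onto a component of $\mathbb O(k)$. At a generic point it is therefore a submersion with Jacobian $\approx1$. Hence $h(g)\ge h(g^k|g)=\dim\mathbb O(k)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{formula}]
Since $z_r$ is determined by $(p_r,g)$, the left side of \eqref{eqformula} is at most the right side. Let $\Delta(m,t)\ge0$ be the difference, and suppose that its maximum is positive.

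\smallskip
\emph{Step 1: an extremal range of scales.}
Choose a shortest interval $[m,t]$ on which the maximum is attained. Fix a typical value of $p_m$, and replace $p$ by $\delta^{-m}(p-p_m)$ and $\delta$ by $\delta^{t-m}$. The finer digits of $g$ are independent of $p$ and play no role. So we may assume that
\begin{equation}\label{extremal}
\Delta(0,1)>\Delta(m,t)\quad\text{whenever }[m,t]\ne[0,1].
\end{equation}
Put $\iota=h(p|G)$. Then
\begin{equation}\label{deficit}
h(x)+h(y)=h(z|g)+\iota<d+\iota.
\end{equation}
Moreover,
\begin{equation}\label{twoends}
h(p_r|G)>0\quad\text{for all }r>0.
\end{equation}
Indeed, otherwise $h(z|g)=h(p_r)+h(z|p_r,g)$, which gives $\Delta(0,1)\le\Delta(r,1)$.

\smallskip
\emph{Step 2: a random circle of rotations.}
Write $\R^d=\C\times\R^{d-2}$, and let $R_\theta$ rotate the first factor. Sample $K\in\od$ from Haar measure. After restricting to a small coordinate patch we can write $Kg=R_\theta K'$, where $(K,K',\theta)$ are smooth coordinates for $(K,g)$ and $|\theta|\le1$. Put
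$$Kx=(X,X^\perp),\qquad K'y=(Y,Y^\perp),\qquad w=X^\perp-Y^\perp,\qquad \tau=\tan(\theta/2).$$
Then $Kz=(X-e^{i\theta}Y,w)$, and
$$\zeta:=(1-i\tau)(X-e^{i\theta}Y)=\xi+\tau\eta,\qquad\xi=X-Y,\quad\eta=-i(X+Y).$$
Apply Lemma \ref{kakeya} with $c=(K,K',w)$, and note that $(\zeta,\tau,c)$ and $(G,K)$ determine each other. Since $w$ is a generic projection of $z$ to $\R^{d-2}$, Lemma \ref{proj} gives $r\in[a,1]$ with
$$h(z|g)=h(z_a|g)+h(w|z_a,g,K)+2(1-a)\ge h(z_r|g)+d(1-r)+2(r-a).$$
Hence $\Delta(0,1)\le\Delta(0,r)-2(r-a)$, and \eqref{extremal} forces $a=r=1$.

Let $\rho(Y,Y^\perp)=(e^2\bar Y,Y^\perp)$ and $U=K^{-1}\rho K'$, and consider the motion $\mathbf U=(U,x-Uy)$. We have $e\cdot\xi+i\,e\cdot\eta=\bar e(X-e^2\bar Y)$. So Lemma \ref{kakeya} shows that $e$ and $\mathbf U$ are determined by $(p,K,K')$, and also by $(G,K)$. A direct computation gives
$$U=\sigma_ng,\qquad n=K^{-1}(iee^{i\theta/2},0)\in P:=K^{-1}(\C\times\{0\}).$$

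Let $p'$ be a copy of $p$ over $(G,K,\mathbf U,n)$, and put $v=p'-p=(v^A,v^B)$. Then $v^A=gv^B+O(\delta)=Uv^B+O(\delta)$, and so
\begin{equation}\label{perp}
n\cdot v^A=O(\delta).
\end{equation}
By \eqref{twoends}, $|v^A|\approx|v^B|\approx1$. Also
\begin{equation}\label{vent}
h(v|p,g,K)=h(v|p,g)=\iota.
\end{equation}

\smallskip
\emph{Step 3: the normal $n$.}
By \eqref{vent}, $n$ and $v$ are independent given $(p,g)$, so \eqref{perp} gives $h(n|p,g)\le d-2$. On the other hand $h(P|p,g)=2(d-2)$ and $h(P|n)\le d-2$. Therefore
\begin{equation}\label{nent}
h(n|p,g,v)=h(n|p,g)=d-2,\qquad h(P|p,U,n)=h(P|p,g,n)=d-2.
\end{equation}
Since $\theta$ is generic over $(p,K,K')$, we also have $h(n|p,U,P)=1$. A copy $n'$ of $n$ over $(p,U,P)$ thus has $|n\wedge n'|\approx1$, and $n,n'$ determine $P$. So $h(n'|p,U,n)=(d-2)+1$. It follows that \emph{$n$ is generic over $(p,U)$}. As $h(U,n|p)=h(g,n|p)=D+d-2$, we get
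\begin{equation}\label{Uent}
h(U|p)=D-1.
\end{equation}

The motion $G$ is determined by $(\mathbf U,n,n\cdot x)$. Hence $h(v|p,U)\le h(p|\mathbf U)=h(p|\mathbf U,n)\le1+\iota$. Conversely, $I(v;n|p,U)\ge1$ by \eqref{perp}, and $h(v|p,U,n)\ge\iota$ by \eqref{vent}. Thus
\begin{equation}\label{vU}
h(v|p,U)=1+\iota.
\end{equation}

\smallskip
\emph{Step 4: the stabilizer.}
By \eqref{vent}, \eqref{Uent} and \eqref{vU}, $h(U,v|p)=D+\iota=h(g,v|p)$. So $h(\sigma_ng|p,v)=h(g|p,v)$. Fix a typical value of $(p,v)$. Up to $O(\delta)$, the map $g$ lies in the coset of $\mathbb O(d-1)$ taking the direction of $v^B$ to that of $v^A$. By \eqref{nent}, $n$ is generic over $g$ in the unit sphere of $(v^A)^\perp$. Lemma \ref{reflect} gives $h(g|p,v)=D-(d-1)$, that is,
\begin{equation}\label{vexact}
h(v|p)=d-1+\iota.
\end{equation}

Let $(v',n')$ be a copy of $(v,n)$ over $(p,U)$. Then $n'$ is generic over $v$, so $|n'\cdot v^A|\approx1$, while $n'\cdot v'^A=O(\delta)$. Hence $|v^A\wedge v'^A|\approx1$. The pair $(v,v')$ therefore prescribes $U$ on a two-dimensional plane, and $h(U|v,v')\le D-(2d-3)$. By \eqref{Uent} and \eqref{vU},
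$$h(v,v'|p)\ge(D-1)+2(1+\iota)-D+(2d-3)=2(d-1+\iota).$$
By \eqref{vexact}, $v$ and $v'$ are independent given $p$. Both lie near the graph of $U$, so
$$\mathcal B(v,v'):=v^A\cdot v'^A-v^B\cdot v'^B=O(\delta).$$

\smallskip
\emph{Step 5: the contradiction.}
Let $v^1,\dots,v^d$ be successive copies of $v'$ over $(p,v)$. Then $v,v^1,\dots,v^d$ are mutually independent given $p$. The direction $\omega=v/|v|$ satisfies $h(\omega_t|p)\ge(d-1)t$, since $h(g_t|\omega_t)\le(D-d+1)t$. The same holds for the direction of each $v^i$. So $v^i$ is at distance $\approx1$ from the span of its predecessors, and $|v^1\wedge\dots\wedge v^d|\approx1$.

Let $\Pi\subset\R^{2d}$ be the $\mathcal B$-orthogonal complement of their span. It has dimension $d$, the vector $v$ is within $O(\delta)$ of it, and $\omega$ is generic over $(p,\Pi)$ in its unit sphere. But $\mathcal B(\omega,\omega)=O(\delta)$. It follows that $|\mathcal B(u,u)|\le\frac12|u|^2$ on $\Pi$, as otherwise $\omega$ would lie in a sublevel set of measure $\les\delta^{1/2}$. Both coordinate projections $\Pi\to\R^d$ are therefore bi-Lipschitz, and
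$$h(x)=h(x+v^A)\ge h(v^A|p,\Pi)=h(v|p,\Pi)=d-1+\iota.$$
The same holds for $y$. Now \eqref{deficit} gives $d+\iota<2$, which is false.
\end{proof}

\section{Proof of Theorem \ref{decay}}

For a function $F(g,z)$ on the motion group, put
$$TF(x,y)=\int_{\od}F(g,x-gy)\,dg.$$
Call a pair $p=(x,y)$ of bounded independent variables \emph{resonant} if $|TF(p)|\ges1$ for some $F$ such that $|F|\lesssim1$ and every $F(g,\cdot)$ has Fourier support in $\{|\xi|\sim1/\delta\}$. Resonance is preserved by rigid motions of $x$, by exchanging $x$ and $y$, and by fixing typical values of a function of $x$ and a function of $y$. It is also preserved by \emph{zooming at $m<1$}: fix a typical value of $p_m$, and replace $p$, $\delta$ and $F$ by
$$\delta^{-m}(p-p_m),\qquad\delta^{1-m},\qquad F(g,x_m-gy_m+\delta^mz).$$

Let $\Phi(t)=h(p_t)-dt$. Call $t<1$ a \emph{record} if $\Phi(r)>\Phi(t)$ for all $r\in(t,1]$. Call a record \emph{good} if $h(x_t)$ and $h(y_t)$ have right derivatives $a,b$ there, with $a+b>d$. We note that
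\begin{equation}\label{good}
\text{if }t_0<t_1\text{ and }\Phi(t_0)<\min_{[t_1,1]}\Phi,\text{ then }(t_0,t_1)\text{ contains a good record.}
\end{equation}
Indeed, the last time at which $\Phi$ takes any intermediate value is a record, and the Lipschitz function $\Phi$ maps null sets, and the set where $\Phi'=0$, to null sets.

\begin{proposition}\label{noresonance}
A resonant pair has no good record.
\end{proposition}

This implies Theorem \ref{decay}. If the theorem fails, duality gives scales $\delta=2^{-j}$ and functions $F$ as above with $\int|TF|\,d\mu_1d\mu_2\approx1$. Conditioning on the set where $|TF|$ is at least half its mean produces a resonant pair with $\Phi(1)\ge s_1+s_2-d>0$. By \eqref{good} it has a good record.

To prove the proposition we may zoom, and assume that $0$ is a good record. Then $\Phi(t)\ge\epsilon t$ on $[0,1]$ for some $\epsilon>0$, and there are arbitrarily small positive good records. If $g$ is generic over $p$, Proposition \ref{formula} gives
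\begin{equation}\label{fiber}
h(G_t)=(D+d)t,\qquad h(p_r|G_t)=\min_{[r,t]}\Phi\ge\epsilon r\quad(r\le t).
\end{equation}

\subsection{Resonance forces collinearity}

We use superscripts for coordinates. Given $0<w\le1$, write
$$\tilde x=(x^1,\dots,x^{d-1},x^d/w),\qquad\tilde\xi=\delta(\xi^1,\dots,\xi^{d-1},\xi^d/w).$$

\begin{lemma}\label{lines}
Let $p$ be resonant, $w\approx\delta^\omega$, and $|x^d|\lesssim w$. Suppose that the Fourier supports of the functions $F(g,\cdot)$ lie in a set $\Xi$ on which $|\tilde\xi|\sim1$. Let $0<t\le t'<\frac12-\omega$, and suppose that $h(p_r,\tilde x_t)-dr$ attains its minimum over $[t',1]$ at $r=t'$. Then we can adjoin $g$, generic over $p$, and a line $L$, independent of $(p,g)$ given $G_{t'}$, such that $\operatorname{dist}(\tilde x,L)\les\delta^t$. The direction of $L$ is within $o(1)$ of that of some $\tilde\xi$ with $\xi\in\Xi$.
\end{lemma}

\begin{proof}
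Let $\kappa\approx1$ be a small constant multiple of the lower bound for $|TF(p)|$. Smoothing $F$ in $g$ at scale $\kappa\delta$ changes $TF$ by $\lesssim\kappa$. So we may assume that $F$ has Lipschitz constant $\les1/\delta$.

Put $\rho=\kappa\delta^{1-t}$. Let $\mathcal R$ be the box of pairs $(S,\zeta)$, with $S$ a skew matrix and $\zeta\in\R^d$, in which entries carrying the index $d$ have size at most $\rho/w$ and all others have size at most $\rho$. Note that $(\rho/w)^2\le\delta^{1+\epsilon_1}$ for a fixed $\epsilon_1>0$. Let $\psi(S)$ be a smooth probability density adapted to the first factor of $\mathcal R$. For a bounded point $q$ with $|q^d|\lesssim w$, average $F$ over small rotations about $q$:
$$F_q(G)=\int\psi(S)F\big((e^S,q-e^Sq)\,G\big)\,dS.$$
Then $TF_q(x,y)=\int\psi(S)\,TF(q+e^S(x-q),y)\,dS$. Define $q$ by $\tilde q=\tilde x_t$. The rotation moves $x$ by $\lesssim\kappa\delta$ in the first $d-1$ coordinates and by $\lesssim\kappa\delta/w$ in the last. By Bernstein's inequality, $|TF_q(p)|\ges1$.

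Sample $g$ from Haar measure, and refine so that $|F_q(G)|\ges1$. Proposition \ref{formula}, conditioned on $\tilde x_t$, gives $h(z|p_{t'},q,g)=d(1-t')$. Hence $h(G|G_{t'},q)=(D+d)(1-t')$. Let $\Gamma$ be the ball of radius $C\delta^{t'}$ about $G_{t'}$ in the motion group. By the Lipschitz bound, for typical values of $(G_{t'},q)$,
\begin{equation}\label{large}
\frac1{|\Gamma|}\int_\Gamma|F_q|^2\ges1.
\end{equation}

Let $\chi$ be a smooth cutoff adapted to $\mathcal R$ and equal to $1$ on a large constant dilate of it. For a motion $H$, put $\Psi_H(S,\zeta)=\chi(S,\zeta)F((e^S,\zeta)H)$. On dilates of $\mathcal R$ the group law is additive up to $O((\rho/w)^2)$. So for $(S_0,\zeta_0)\in\mathcal R$,
$$F_q\big((e^{S_0},\zeta_0)H\big)=\int\psi(S)\Psi_H(S_0+S,\zeta_0-Sq)\,dS+O(\delta^{\epsilon_1}).$$
Let $(J,\xi)$ be dual to $(S,\zeta)$. Let $\lambda_\Gamma$ be the average over $H\in2\Gamma$ of the measures $|\mathcal R|^{-1}|\widehat\Psi_H|^2\,dJ\,d\xi$. It has mass $\lesssim1$ and does not depend on $q$. By \eqref{large}, invariance of Haar measure and Plancherel's theorem,
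$$\int|\widehat\psi(J-\xi\wedge q)|^2\,d\lambda_\Gamma(J,\xi)\ges1.$$
Up to negligible tails, $\lambda_\Gamma$ lives where $\tilde\xi$ is within $O(\delta^t)$ of the image of $\Xi$. The integrand is negligible unless $\tilde\xi\wedge\tilde q$ is within $O(\delta^t)$ of a value specified by $J$. This confines $\tilde q$ to the $O(\delta^t)$-neighborhood of a line $L(J,\xi)$ parallel to $\tilde\xi$. Sample $(J,\xi)$ from the normalized measure $\lambda_\Gamma$, and refine to this event.
\end{proof}

\begin{lemma}\label{tangent}
Let $p$ be resonant, let $0$ be a good record, and suppose that $|x^d|\lesssim\delta^\omega$ with $0<\omega<\frac12$. After a refinement, $F$ can be chosen so that $|\xi^d|\lesssim w/\delta$ on its Fourier support, where $\delta^\omega\le w\les\delta^\omega$.
\end{lemma}

\begin{proof}
Split $F$ into bounded pieces with $|\xi^d|\sim w/\delta$, for dyadic $w\in[\delta^\omega,1]$, the lowest piece containing all smaller $|\xi^d|$. After a refinement, one piece still witnesses resonance. Suppose that it has $w\approx\delta^{\omega'}$ with $\omega'<\omega$. Take a small record $0<t<\omega-\omega'$. Then $|\tilde x^d|\le\delta^t$, so Lemma \ref{lines} applies with $t'=t$. The line $L$ is transverse to $\{\tilde x^d=0\}$, and hence determines $x_t$. This gives $h(p_t|G_t)=0$, contrary to \eqref{fiber}.
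\end{proof}

\subsection{Collinearity forces planes}

Two planes whose dimensions add up to $d+1$ typically meet in a line. The next lemma says that locally there is no other source of collinear intersections. The comparison of nearby projections in its last step follows an idea from the projection theorems of Orponen \cite{O} and Wu \cite{Wu}.

\begin{lemma}\label{planes}
Let $a+b=d+u$ with $u>0$. There is $t_*>0$, depending only on $d$ and $u$, with the following property. Suppose that $x,y$ are independent, $g$ is generic over $p$, and $h(x_t)=at$, $h(y_t)=bt$ for all $t$. Suppose that $x$ lies within $O(\delta)$ of a line $L$ which is independent of $p$ given $G$. Then, after a refinement, $x$ and $y$ lie within $O(\delta^{1/2+t_*})$ of two planes, determined by $(p_{1/2},g)$, whose dimensions add up to $d+1$.
\end{lemma}

\begin{proof}
\emph{Step 1: the line at each scale.}
For $m\le t$ we have
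\begin{equation}\label{facts}
h(z_t|p_m,g)=d(t-m),\qquad h(p_t|G)=h(p_t|G_t)=ut,\qquad h(L_t|G_t)=0.
\end{equation}
The first two statements follow from Proposition \ref{formula}. For the third, let $p'$ be a copy of $p$ over $(G,L)$. Then $h(p_t,p_t'|G,L)=2ut\ge h(p_t,p_t'|G_t)$, so $(p_t,p_t')$ is independent of $L$ given $G_t$. But $|x-x'|\approx1$, so $(p_t,p_t')$ determines $L_t$.

It follows that $u\le1$. It also follows that $\Omega_t$ is determined by $(p_t,g_t)$, where $\Omega$ is a unit vector along $L$.

\smallskip
\emph{Step 2: linearization.}
Fix $0<n\le\frac1{16}$ and $3n\le m\le1-n$. It suffices to treat countably many pairs $(n,m)$, and we do so simultaneously. In this step everything is conditioned on $p_{m-n}$. Put
$$\hat p=\delta^{n-m}(p-p_{m-n}),\qquad\hat z=\hat x-g\hat y,\qquad\hat G=(g,\hat z),\qquad\hat L=\hat x+\R\Omega.$$
These satisfy \eqref{facts} at scales $t\le2n$, with $\hat G_{2n}$ in place of $G$. To check the third statement, note that $\hat L_t$ is determined by $(g,\hat z_t)$, while $\hat L_t$ and $\hat z_t$ are both determined by $(p,g_t)$. The finer digits of $g$ are independent of $(p,g_t)$, so they can be dropped.

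Choose $g^0\in\od$, a unit vector $\Omega^0$ and a point $o$, depending only on $g_n$, $\Omega_n$ and $\hat L_n$ respectively, within $O(\delta^n)$ of $g$, $\Omega$ and $\hat L$. Let $\pi$ be the orthogonal projection to $(\Omega^0)^\perp$. Define
$$\ell=\Omega^0\cdot(\hat x-o),\quad X=\delta^{-n}\pi(\hat x-o),\quad Z=\delta^{-n}(\hat x-g^0\hat y-\hat z_n),\quad\tau=\Omega^0\cdot Z.$$
We regard these at precision $\delta^n$. We have $Z=S\hat x+\zeta$, where
$$S=\delta^{-n}(\mathrm{Id}-g^0g^{-1}),\qquad\zeta=\delta^{-n}(g^0g^{-1}\hat z-\hat z_n).$$
At this precision $S$ is skew, and $(S,\zeta)$ are coordinates for $\hat G_{2n}$ given $\hat G_n$. In particular they are generic over $\hat G_n$. Up to $O(\delta^n)$,
\begin{equation}\label{Z}
\pi Z=\pi(So+\zeta)+\ell\beta,\qquad\tau=\Omega^0\cdot(So+\zeta),\qquad\text{where }\beta=\pi S\Omega^0.
\end{equation}
So $v=(\ell,\pi Z,X)\in\R^{2d-1}$ lies on a line determined by $\hat G_{2n}$. Its direction is $(1,\beta,\gamma)$, where $\gamma=\delta^{-n}\pi\Omega$.

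We check the hypotheses of Lemma \ref{beck} at precision $\delta^n$. Take $c^0=(\hat G_n,\tau_n)$ as the conditioning variable, and let $\Lambda$ consist of $\hat G_{2n}$, $c^0$ and this line. By \eqref{facts}, $h(\ell_t|\Lambda)=h(\ell_t|\hat G_n)=ut$, and $Z$ is generic over $(\hat p_n,g_n)$. Hence $v^*=(\ell,\pi Z)$ has
$$h(v_t^*|c^0)=(d-1+u)t\qquad(t\le n).$$
Next, $X_n$ is determined by $(\hat p_n,g,Z_n)$, and as above $g$ can be replaced by $g_n$. Since $(\hat G_n,\ell_n)$ determines $\hat p_n$, we get $h(v_n|c^0)=(d-1+u)n$ and $I(v_n;\Lambda|c^0)=(d-1)n$. Finally let $v'$ be a copy over $\Lambda$. Then $|\ell-\ell'|\approx1$, and $(\ell_n,\ell_n')$ is independent of $(S,\zeta)$ given $\hat G_n$. By \eqref{Z}, $(\pi Z,\pi Z',\tau)$ is generic over $(\ell_n,\ell_n',\hat G_n)$. So $h(v_n,v_n'|c^0)=2(d-1+u)n$, which is the required independence.

Lemma \ref{beck}, with $k=d$, now gives $t_0=\epsilon_0n$, where $\epsilon_0$ depends only on $d,u$, and
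\begin{equation}\label{affine}
X=M\pi Z+e^0+\ell e^1+O(\delta^{t_0}),\qquad\gamma=M\beta+e^1+O(\delta^{t_0}).
\end{equation}
Here $M,e^0,e^1$ are determined by $(p_{m-n},c^0)$, and hence by $(p_{m+n},g_n)$. The second equation follows by subtracting the first from the same equation for a copy of $v$.

The vectors $\beta,\gamma$ do not depend on $m$, and $\beta$ is generic over $(p,g_n)$. So the second equation shows that $M$ and $e^1$ do not depend on $m$, up to $O(\delta^{t_0})$. Using $m=3n$, we may take them to be determined by $(p_{4n},g_n)$.

\smallskip
\emph{Step 3: $M$ is a projection.}
Now let $\frac12\le m\le\frac34$ and $c=(p_m,g_n)$. Write
$$\delta^{-m}(x-x_m)=X+X^\parallel\Omega^0,\qquad\delta^{-m}g^0(y-y_m)=Y+Y^\parallel\Omega^0,\qquad X,Y\perp\Omega^0.$$
Up to summands determined by $c$, this $X$ is the previous one, $\pi Z=X-Y$, and $\tau=X^\parallel-Y^\parallel$. Put $E=(\mathrm{Id}-M)X+MY$, and let $t\le t_0$. By \eqref{affine}, $E_t$ is determined by $(c,\tau_n)$. By \eqref{facts}, $\tau_n$ is independent of $p_{m+t}$ given $(c,\tau_t)$. So $E_t$ is determined by $(c,\tau_t)$.

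Given $(c,X_t^\parallel,Y_t^\parallel)$, the two summands of $E$ are independent, so each of them is determined at scale $t$. On the other hand,
\begin{equation}\label{slices}
h(X_t|c,X_t^\parallel)+h(Y_t|c,Y_t^\parallel)\ge(d-2+u)t.
\end{equation}
List the singular values of $\mathrm{Id}-M$ and of $M$ together as $\delta^{\sigma_i+o(1)}$, with $\sigma_i\in[0,\infty]$. By \eqref{slices}, $\sum_i\min\{\sigma_i,t_0\}\ge(d-2+u)t_0$. Let $T_A$ and $T_B$ be the spans of the singular vectors with $\sigma_i>0$, for $\mathrm{Id}-M$ and $M$ respectively. Since $M$ is nearly the identity on $T_A$ and nearly zero on $T_B$, these spaces meet at angle $\approx1$. So at most $d-1$ of the $\sigma_i$ are positive. It follows that exactly $d-1$ are, each being at least $t_1:=ut_0$.

Thus $(\Omega^0)^\perp=T_A\oplus T_B$. With $P_A,P_B$ the associated projections, $M=P_A+O(\delta^{t_1})$. For $t\le t_1$ we conclude that
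\begin{equation}\label{quot}
(P_BX)_t\text{ and }(P_AY)_t\text{ are determined by }(c,\tau_t).
\end{equation}
Let $X^*=P_A^TX$. Together with $P_BX$ it determines $X$. If $T_A\ne0$, then \eqref{slices}, \eqref{quot} and independence give
\begin{equation}\label{star}
h(X_t^*|c,X_t^\parallel)\ge(\dim T_A-1+u)t\ge ut\qquad(t\le t_1).
\end{equation}
Also, with $\Omega^1=\Omega^0+\delta^ne^1$, up to $O(\delta^{n+t_1})$,
\begin{equation}\label{Omega}
\Omega=\Omega^1+\delta^nP_A\beta,\qquad g^0g^{-1}\Omega=\Omega^1-\delta^nP_B\beta.
\end{equation}
In particular $h(\Omega_{r'}|p,g_r)=(r'-r)\dim T_A$ for $n\le r\le r'\le n+t_1$. These intervals overlap as $n$ varies, so $\dim T_A$ does not depend on $n$.

\smallskip
\emph{Step 4: the component along the line is generic.}
Suppose $T_A\ne0$. For $[m,m+t]\subset[\frac12,\frac34]$ put
$$f(m,t)=h\big((\delta^{-m}\Omega\cdot(x-x_m))_t\,|\,p_m,g\big),\qquad f_*=\liminf_{t\to0}\,\inf_m\frac{f(m,t)}t.$$
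The chain rule gives $f(m,t+t')\ge f(m,t)+f(m+t,t')$, so $f(m,t)\ge f_*t$ always. We claim that $f_*=1$.

Put $R=\delta^{-n}\big(\delta^{-m}\Omega^1\cdot(x-x_m)-X_n^\parallel\big)$. By \eqref{Omega}, $f(m,n+t_1)-f(m,n)$ is the entropy of $(R+\beta\cdot X^*)_{t_1}$ given $(c,X_n^\parallel,\beta_n)$. By Lemma \ref{proj}, for some $r\le t_1$,
\begin{align*}
f(m,n+t_1)&\ge h(X_n^\parallel,X_r^*,R_r|c)+t_1-r\\
&\ge f(m,r)+h(X_r^*|c,X_r^\parallel)+f(m+r,n-r)+f(m+n,r)+t_1-r\\
&\ge f_*(n+t_1)+\min\{u,1-f_*\}\,t_1.
\end{align*}
In the second line we revealed $X_r^\parallel,X_r^*,X_n^\parallel,R_r$ in turn, conditioning the last two also on $p_{m+r}$ and $p_{m+n}$ respectively. In the third we used \eqref{star}. Since $t_1/n$ is a positive constant, letting $n\to0$ proves the claim.

Take $n=\frac1{16}$, $m=\frac12$ and $t_*=t_1$. By the claim, $h(\tau_{t_*}|c,y)=t_*$, so $\tau_{t_*}$ is independent of $y$ given $c$. By \eqref{quot}, $(P_AY)_{t_*}$ is determined by $c$. So $y$ lies within $O(\delta^{1/2+t_*})$ of a plane of dimension $\dim T_B+1$ determined by $c$. If $T_A=0$ the same conclusion is trivial. The symmetric argument, with $g^{-1}\Omega$ and the second formula in \eqref{Omega}, puts $x$ near a plane of dimension $\dim T_A+1$.
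\end{proof}

Call a resonant pair \emph{flat} if $0$ is a good record and, for some $t_0>0$, the points $x,y$ lie within $\delta^{t_0}$ of nonrandom planes $V,V'$ of dimensions $k\le l$ with $k+l=d+1$.

\begin{lemma}\label{flat}
If some resonant pair has a good record, then a flat pair exists.
\end{lemma}

\begin{proof}
We may assume that $0$ is a good record, with derivatives $a,b$. Put $u=a+b-d$ and take $t_*$ from Lemma \ref{planes}. For a small record $s>0$, adjoin $g$ and $L$ by Lemma \ref{lines}, with $w=1$ and $t=t'=s$. Put $m=s/2$ and $m'=(\frac12+t_*)s$.

For each $k$ and each value of $x_m$, repeatedly select the $k$-plane whose $\delta^{m'}$-neighborhood contains the most unassigned values of $x_{m'}$, and assign these values to it. Let $V_k$ be the plane assigned to $x$. Refine so that the number of values assigned to $V_k$ is $\approx\delta^{-\alpha_k}$. Then
$$h(V_k|x_m)\le h(x_{m'}|x_m)-\alpha_k.$$
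Moreover, for each value of $x_m$, the $\delta^{m'}$-neighborhood of any $k$-plane now contains $\les\delta^{-\alpha_k}$ values of $x_{m'}$. Define $V_l'$ for $y$ in the same way.

Let $s\to0$ through records. For each $s$ choose one term far out in the corresponding sequence, and regard it at the scale $\delta^s$. The resulting diagonal sequence satisfies the hypotheses of Lemma \ref{planes}. Let $k,l$ be the dimensions it provides. Conditioning on $(y,g)$ does not change the entropy of $x$, so the counting bound above gives $\alpha_k\ge at_*s-o(s)$ along a subsequence. Hence $h(V_k|x_m)=o(s)$, and likewise $h(V_l'|y_m)=o(s)$.

Return to the original sequence, for one small such $s$, and fix a typical value of $(p_m,V_k,V_l')$. For every $r\ge(m+m')/2$, the new profile satisfies
$$\Phi(r)-\Phi(m)\ge ut_*s/2-o(s)>0.$$
By \eqref{good} there is a good record in $(m,(m+m')/2)$. Zoom there, and exchange $x$ and $y$ if necessary.
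\end{proof}

\subsection{From planes to thin slabs}

The choice of scales in the next proof is that of Keleti and Shmerkin \cite{KS} in their work on distance sets.

\begin{lemma}\label{thin}
If $p$ is flat, then after a refinement $x$ lies within $\delta^{1/2}$ of a nonrandom hyperplane.
\end{lemma}

\begin{proof}
We have $k\le d-1$ and $l\ge2$. Since $a\le k$, $b\le l$ and $a+b>d$, we also have $a>k-1$ and $b>1$. Let $\omega$ be the supremum of those $\omega'\le\frac12$ for which, along a subsequence, some slab of width $\delta^{\omega'}$ contains $x$ with probability $\approx1$. Then $\omega>0$, and the supremum is attained by a diagonal argument. Suppose $\omega<\frac12$. Refine and move $x$ so that $|x^d|\le\delta^\omega$, and take $F,w$ from Lemma \ref{tangent}. Let $t>0$ be a sufficiently small record.

We first show that $x_t$ determines $\tilde x_t$. Let $t'$ minimize $h(p_r,\tilde x_t)-dr$ over $r\in[t,1]$. Then $\epsilon t'\le\Phi(t')\le(d+1)t$, so Lemma \ref{lines} applies. As $\omega>0$, the line $L$ makes an angle $\gtrsim1$ with the last coordinate axis. So $\tilde x_t$ is determined by $(x_t,L)$, and hence by $(p_t,G_{t'})$. This gives
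$$h(z_{t'}|p_t,\tilde x_t,g)\le d(t'-t)-h(\tilde x_t|p_t).$$
Comparing with \eqref{eqformula}, conditioned on $\tilde x_t$, we find $r\in[t,t']$ with $\Phi(r)-\Phi(t)+h(\tilde x_t|p_r)\le0$. Since $t$ is a record, $r=t$ and $h(\tilde x_t|x_t)=0$. We may therefore apply Lemma \ref{lines} afresh with $t'=t$.

Let $p'$ be a copy of $p$ over $\Lambda=(G_t,L)$. We show next that $x_t$ and $x_t'$ are independent. By \eqref{fiber}, $\varrho:=|y-y'|\approx1$. So $(p_t,p_t')$ determines $G_t$ up to the stabilizer $\mathbb O(d-1)$, and
$$h(p_t,p_t')\ge(D+d)t+2\Phi(t)-(D-d+1)t=2h(p_t)-t.$$
Since $\varrho_t$ is determined by $(x_t,x_t')$ and also by $(y_t,y_t')$, this implies
\begin{equation}\label{budget}
I(x_t;x_t')+I(y_t;y_t')+h(\varrho_t)\le t.
\end{equation}

Up to $O(\delta^t)$, the vector $y-y'$ is parallel to both $V'$ and $g^{-1}V$. These planes have a single common direction $\theta$, which is generic over $p$ among directions in $V'$. If $r'/2\le r\le r'\le t$, then $(y_r,y_t',\varrho_t)$ determines $\theta_r$, and it determines $\theta\cdot(y-y_r)$ to within $O(\delta^{r'})$. Given $r'$, let $r$ minimize $h(y_r)-r$ on $[r'/2,r']$. Lemma \ref{proj} then gives
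$$I(y_{r'};y_t',\varrho_t\,|\,y_r)\ge r'-r.$$
Since $h(y_r)=br+o(r)$ with $b>1$, and $t$ is small, we have $r\le\frac34r'$. Iterating from $r'=t$ and summing, we get $t\le I(y_t;y_t',\varrho_t)\le I(y_t;y_t')+h(\varrho_t)$. By \eqref{budget}, $I(x_t;x_t')=0$.

Now apply Lemma \ref{beck} at precision $\delta^t$, with $v=\tilde x$ and $v^*=(x^1,\dots,x^{d-1})$. Its hypotheses hold for small $t$: we have $h(\tilde x_r)\ge h(x_r)=ar+o(r)$ with $k-1<a\le k$, while
$$I(\tilde x_t;\Lambda)=h(x_t)-\Phi(t)\le(a-\epsilon)t+o(t).$$
So $x^d/w$ is an affine function of $v^*$ up to $O(\delta^{\epsilon_0t})$. After multiplying by $w$, this puts $x$ within $O(\delta^{\omega+\epsilon_0t})$ of a hyperplane, contrary to the choice of $\omega$.
\end{proof}

\subsection{Thickening}

\begin{proof}[Proof of Proposition \ref{noresonance}]
If the proposition fails, Lemma \ref{flat} gives a flat pair, with some $t_0>0$. Choose good records $0=m_0<m_1<\dots<m_{d+1}<\min\{t_0,\frac12\}$, and put $m_i'=(m_i+m_{i+1})/2$. Perform the following for $i=0,\dots,d$ in turn.

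Fix a typical value of $p_{m_i}$. The zoomed pair is flat. By Lemma \ref{thin}, expressed in the original coordinates, $x$ lies within $\delta^{(1+m_i)/2}$ of a hyperplane, with unit normal $e_i$. Apply Lemma \ref{tangent} to the zoomed pair, with $\omega$ close to $\frac12$. We may then assume that on the Fourier support of $F$,
$$|\xi\cdot e_i|\le\delta^{\epsilon'-(1+m_i')/2}$$
for some $\epsilon'>0$. Sample $\lambda_i$ uniformly from $[0,\delta^{(1+m_i')/2}]$, and replace $x$ by $x+\lambda_ie_i$. This changes $TF(p)$ by $\lesssim\delta^{\epsilon'}$, so the pair is still resonant. The entropy $h(x_t)$ does not decrease, and it is unchanged for $t\le\frac12$. So the later $m_j$ remain good records, and the process can continue.

Let $i<j$. At stage $j$, the point $x$ lies in a slab of width $2\delta^{(1+m_j)/2}$ normal to $e_j$. Given all the other summands of $x$, the variable $\lambda_i$ still has full entropy in its interval. Hence $|e_i\cdot e_j|\les\delta^{(m_j-m_i')/2}\to0$. We have found $d+1$ almost orthogonal unit vectors in $\R^d$, which is impossible.
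\end{proof}

\section{Proof of Theorem \ref{main}}

Choose Frostman measures $\mu_1,\mu_2$ on compact subsets of $A,B$. After restriction and translation they are supported in $[0,1)^d$. For \eqref{dimsum}, take their exponents $s_1,s_2$ close to the dimensions of $A,B$. By Theorem \ref{spread} with $m=0$ and the Borel--Cantelli lemma, for almost every $g$ the measure $\nu_g$ has lower local dimension at least $\min\{d,s_1+s_2\}$ at $\nu_g$-almost every point. This proves \eqref{dimsum}.

For \eqref{inter}, take the exponents $s_1,s_2$ of the statement. Let $\phi_\delta$ be the normalized indicator function of $B(0,\delta)$. By Theorem \ref{decay}, where we may assume $\eta<1$, the measures $\nu_g^Q$ have densities, and
$$\int\|\nu_g^Q-\nu_g^Q*\phi_\delta\|_1\,dg\lesssim\sum_{j\ge0}\min\{1,2^j\delta\}\,2^{-\eta j}\lesssim\delta^\eta.$$
Put $m=\eta/(2d)$, and let $\delta^m=2^{-n}$, so that $Q=Q(x)$ is a dyadic cube of side $2^{-n}$. Write $z=x-gy$. Summing over the $\delta^{-dm}$ cubes, the event $\nu_g^Q(z)>2\nu_g^Q*\phi_\delta(z)$ has $(\mu_1\times\mu_2\times dg)$-measure $\lesssim\delta^{\eta/2}$. Combine this with Theorem \ref{spread} and the Borel--Cantelli lemma. For almost every $(x,y,g)$ and every $\epsilon>0$ we get
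\begin{equation}\label{local}
\nu_g^{Q(x)}(z)\le2^{-n(s_1+s_2-d-\epsilon)}\quad\text{for all large }n.
\end{equation}

Let $\mu_{g,z}$ be the conditional law of $x$, under $\mu_1\times\mu_2$, given $x-gy=z$. For almost every $g$ and $\nu_g$-almost every $z$, it is carried by $A\cap(gB+z)$, and $\mu_{g,z}(Q)=\nu_g^Q(z)/\nu_g(z)$ for all dyadic cubes $Q$. By \eqref{local} and the mass distribution principle,
$$\dimh\big(A\cap(gB+z)\big)\ge s_1+s_2-d$$
for $\nu_g$-almost every $z$. Since $\nu_g$ is absolutely continuous, these $z$ form a set of positive Lebesgue measure. \qed

\section{Sharpness}\label{secsharp}

Let $A,B$ be Ahlfors regular of dimensions $s_1,s_2$, so that $\dimh(A\times B)=s_1+s_2$. The map $(x,y)\mapsto x-gy$ is Lipschitz. Hence $\dimh(A-gB)\le\min\{d,s_1+s_2\}$ for every $g$, and $A-gB$ is null when $s_1+s_2<d$. When $s_1+s_2>d$, Eilenberg's inequality shows that almost every fiber of this map has dimension at most $s_1+s_2-d$. Thus none of the exponents in Theorem \ref{main} can be improved.

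The assumption $d\ge2$ is also needed. Let $A=B\subset[0,1]$ consist of the numbers whose decimal digits lie in $\{0,1,2,3\}$. Then $\dimh A=\log_{10}4>\frac12$, but $A+B$ and $A-B$ have dimension $\log_{10}7<1$.

\end{document}
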